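\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\PP{\mathbb{P}^1}
\newcommand\Pan{\mathbb{P}^{1,\mathrm{an}}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\DeclareMathOperator{\Prep}{Preper}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\title{A uniform bound for the common preperiodic points of two rational maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Given two complex rational maps of degrees $d,e\geq 2$ whose sets of preperiodic points differ, we bound the number of preperiodic points they share in terms of $d$ and $e$ alone. This proves a conjecture of DeMarco--Krieger--Ye. Over $\Qb$, we obtain a uniform Bogomolov-type statement, in which the height gap grows linearly with the height of the pair. We argue by degeneration: the canonical metrics of a sequence of pairs have non-Archimedean limits, and their Deligne pairings commute with the limit. The problem is thereby reduced to a rigidity theorem, which we prove, for two maps with the same canonical measure on the Berkovich line in residue characteristic zero.
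\end{abstract}

\tableofcontents

\section*{Introduction.}

\paragraph{Overview.}

Let $f$ and $g$ be rational maps of $\PP(\C)$ of degree at least two, and let $\Prep(f)$, $\Prep(g)$ be their sets of points with finite forward orbit. Baker--DeMarco (\cite[Theorem 1.2]{BD}) and Yuan--Zhang (\cite{YZ}) showed that these two infinite sets either coincide or have finite intersection. DeMarco--Krieger--Ye conjectured that in the second case, the size of the intersection is bounded in terms of the degree only (\cite[Conjecture 1.4]{DKY2}).

Several cases are known. DeMarco--Krieger--Ye treated the Legendre family of Latt\`es maps (\cite{DKY1}) and the polynomials $z^2+c$ (\cite{DKY2}). For the Latt\`es maps induced by duplication on elliptic curves, the statement is a conjecture of Bogomolov--Fu--Tschinkel, proved by Poineau (\cite{Po}); it also follows from uniform Manin--Mumford theorems in abelian varieties (\cite{Ku}). Mavraki--Schmidt obtained a uniform bound in every one-parameter family of pairs defined over $\Qb$ (\cite{MS}). DeMarco--Mavraki obtained one on a dense Zariski open subset of the space of all pairs of degree $d$ (\cite{DM}), and Gauthier extended this to unequal degrees (\cite{Ga}). These results do not cover arbitrary subvarieties of dimension two or more in the complement of that open set, and to our knowledge the conjecture has remained open.

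\paragraph{The uniform bounds.}

We prove the conjecture, allowing the two degrees to differ.

\bigskip\noindent\textbf{Theorem A (\ref{thm_complex}).}
For all $d,e\geq 2$ there is an integer $B=B(d,e)$ such that any $f,g\in\C(z)$ of degrees $d$ and $e$ satisfy
$$\Prep(f)=\Prep(g)\quad\text{or}\quad \#\big(\Prep(f)\cap\Prep(g)\big)\leq B.$$

\bigskip\noindent We call the pair $(f,g)$ \emph{special} if $\Prep(f)=\Prep(g)$, and \emph{monomial} if a single change of coordinate brings it to the form $(az^{\pm d},bz^{\pm e})$. For a pair defined over $\Qb$, let $\hat h_f$, $\hat h_g$ be the canonical heights, and set
$$h[f,g]=\inf_{A\in\mathrm{PGL}_2(\Qb)}\max\{h(A^{-1}fA),\,h(A^{-1}gA)\},$$
where $h$ is the projective Weil height of the vector of coefficients.

\bigskip\noindent\textbf{Theorem B (\ref{thm_bogomolov}, \ref{cor_az}).}
For all $d,e\geq2$ there are $\varepsilon>0$ and $B$ such that, for every pair of degrees $(d,e)$ over $\Qb$ which is neither special nor monomial,
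$$\#\big\{x\in\PP(\Qb):\ \hat h_f(x)+\hat h_g(x)\leq\varepsilon\max(1,h[f,g])\big\}\leq B.$$
In particular, the Arakelov--Zhang pairing of such a pair is bounded above and below by positive multiples of $\max(1,h[f,g])$ depending only on $d$ and $e$.

\bigskip\noindent Monomial pairs have to be excluded here, as $(z^2,2^{1/n}z^2)$ shows.

\paragraph{Deligne pairings in the non-Archimedean limit.}

Our passage to the limit has a parallel in work of Reboulet (\cite{Reb}). A plurisubharmonic metric of logarithmic growth on a degeneration over the punctured disc has a non-Archimedean limit. Reboulet isolates a class of relatively maximal metrics for which this limit loses nothing to first order: their Deligne pairings commute with it, and two of them drift apart at a rate equal to the distance between their limits (\cite[Theorem B]{Reb}). Questions on the growth of energies thus become questions on non-Archimedean metrics.

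A similar principle holds for the canonical metrics of $f$ and $g$, which are relatively maximal in any holomorphic family. Discs do not suffice to test uniformity, so we prove the extension property that we need for sequences of pairs, each considered at its own place of $\Qb$ (Proposition \ref{prop_extension}). A sequence of counterexamples of unbounded height then produces two non-Archimedean maps with the \emph{same} canonical metric.

Hybrid limits of canonical metrics were studied by Favre (\cite{Fa}), and were applied to the present problem in \cite{DKY1} and \cite{Po}. Limits along ultrafilters were brought into complex dynamics by Luo (\cite{Luo}) and Favre--Gong (\cite{FG}). Normalizing by the height before taking a limit is a basic device in the theory of globally valued fields (\cite{GVF}).

\paragraph{Rigidity of the limit.}

Over $\C$, a pair of maps with the same canonical measure is special or monomial, by work of Levin and Levin--Przytycki (\cite{Le}, \cite{LP}). This is false over a non-Archimedean field (Example \ref{exa_mcmullen}). Our main new ingredient describes the failure.

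\bigskip\noindent\textbf{Theorem C (\ref{thm_rigidity}).}
Let $f,g$ be rational maps of degree at least two over a complete, algebraically closed non-Archimedean field of residue characteristic zero. Assume that they have the same canonical measure, with support $J$. If $J$ is not contained in a segment of the Berkovich line, then $(f,g)$ is special. If it is, then $f^3\circ g$ and $f\circ g\circ f^2$ agree on $J$.

\bigskip\noindent In the second case, the difference of the two compositions is small on $J$. This gives an inequality between Deligne pairings (Proposition \ref{prop_inequality}), and the product formula allows us to choose our places so that this inequality fails in the limit.

\paragraph{Organization of the paper.}

Section \ref{sect_1} collects what we need on canonical metrics and heights. Section \ref{sect_2} is purely non-Archimedean, and proves Theorem C. In Section \ref{sect_3} we take limits of sequences of pairs with many small points. We deduce Theorems A and B in Section \ref{sect_4}.

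\section{Canonical metrics and their pairings.}\label{sect_1}

We fix $d,e\geq2$. Unless stated otherwise, $C,C_0,C_1,\dots$ are positive constants depending only on $d$ and $e$. Exponents on maps denote iteration.

\subsection{Reminders on canonical metrics.}

Let $K$ be an algebraically closed field, complete for a nontrivial absolute value. Either $K=\C$ with its usual absolute value, and we set $\chi=1$, or $K$ is non-Archimedean, and we set $\chi=0$. Accordingly, $\Pan$ is the Riemann sphere or the Berkovich line. Points of $\PP(K)$ are called classical, and we write $X,Y\in K^2$ for lifts of classical points $x,y$. We set $X\wedge Y=X_0Y_1-X_1Y_0$, and use $\|\cdot\|$ for the largest absolute value of the coordinates of a vector, or of the coefficients of a polynomial map.

A rational map $f$ of degree $d$ has a homogeneous lift $F\colon K^2\to K^2$ with $\Res F=1$, unique up to a root of unity. Let $\cP$ be the affine variety of pairs $s=(F,G)$ of degrees $(d,e)$ with $\Res F=\Res G=1$. We write $(f,g)$ for the maps defined by $s$, and set
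$$\lambda=\lambda(s)=\log\max(1,\|F\|,\|G\|),\qquad \omega=\lambda+\chi.$$
We state everything below for $f$; the same holds for $g$.

Each $\Res(F)X_i^{2d-1}$ is a combination of the components of $F$, with coefficients that are universal integer polynomials in $X$ and in the coefficients of $F$. Hence $\big|\log\|F(X)\|-d\log\|X\|\big|\leq C\omega$. The limit $\phi_F=\lim_m d^{-m}\log\|F^m\|$ therefore exists on $K^2\setminus\{0\}$, satisfies $\phi_F\circ F=d\,\phi_F$, and
\begin{equation}\label{eq_uniform}
\big|\phi_F(X)-d^{-m}\log\|F^m(X)\|\big|\leq Cd^{-m}\omega\qquad(m\geq0).
\end{equation}
This is the canonical metric of $f$ on $\mathcal O(1)$. The function $\phi_F-\log\|\cdot\|$ extends continuously to $\Pan$. The curvature of $\phi_F$ is the canonical probability measure $\mu_f$, which satisfies $f^*\mu_f=d\,\mu_f$ and $f_*\mu_f=\mu_f$.

We use the Deligne pairing for this metric in two concrete forms. The first is the local intersection number of two points,
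$$\gamma_f(x,y)=-\log|X\wedge Y|+\phi_F(X)+\phi_F(Y).$$
For a finite set $E\subset\PP(K)$ with $k\geq2$ elements, we define its discrepancy
$$\Delta_f(E)=\frac1{k(k-1)}\sum_{x\neq y\in E}\gamma_f(x,y).$$
The following facts are standard (\cite{BR06}, \cite[Chapters 8 and 10]{BR}).
\begin{itemize}
\item[(P1)] The function $\gamma_f$ extends to a lower semicontinuous function from $\Pan\times\Pan$ to $(-\infty,+\infty]$, and $\int\gamma_f(x,y)\,d\mu_f(y)=0$ for all $x$. It is the normalized Arakelov--Green function of $\mu_f$, and depends only on this measure. In particular, $\mu_f=\mu_g$ implies $\phi_F=\phi_G$.
\item[(P2)] The measure $\mu_f$ is the only probability measure $\nu$ with $\iint\gamma_f\,d\nu\,d\nu\leq0$. Consequently, if $\#E_j\to\infty$ and $\limsup_j\Delta_f(E_j)\leq0$, then the uniform probability measures on the $E_j$ converge weakly to $\mu_f$.
\end{itemize}
The second form is the local height of a divisor. Given a nonzero binary form $P(X)=\prod_{i=1}^k(X\wedge Z_i)$, we set
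\begin{equation}\label{eq_mahler}
M_F(P)=\sum_{i=1}^k\phi_F(Z_i)=\int\big(\log|P|-k\,\phi_F\big)\,d\mu_f,
\end{equation}
where the second equality follows from (P1). The lemmas of Gauss and Gelfond give
\begin{equation}\label{eq_gelfond}
\Big|\log\|P\|-\sum_i\log\|Z_i\|\Big|\leq k\chi.
\end{equation}

\subsection{A lower bound for the discrepancy.}

We need a lower bound with explicit dependence on the maps. The argument is that of Baker (\cite{Ba}).

\begin{lemma}\label{lem_discrepancy}
If $j\geq1$ and $E\subset\PP(K)$ has $(de)^j$ elements, then $\Delta_f(E)$ and $\Delta_g(E)$ are both at least $-C_02^{-j}\omega$.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $f$. Put $D=d^j$, $t=e^j$, $k=tD$, and $F^j=(A_0,A_1)$. Consider the $k$ forms of degree $k-1$
$$A_0^aA_1^{t-1-a}X_0^bX_1^{D-1-b},\qquad 0\leq a<t,\quad 0\leq b<D,$$
which we denote by $b_1,\dots,b_k$. Over any field, they are linearly independent when $\Res F\neq0$. Indeed, in a relation $\sum_aA_0^aA_1^{t-1-a}R_a=0$ with $\deg R_a=D-1$, coprimality forces $A_0$ to divide $R_0$. So $R_0=0$, and we may divide by $A_0$ and repeat. Their determinant in the monomial basis is thus a unit of the ring obtained by inverting $\Res$ in the integer polynomial ring on the coefficients of $F$. As $\Res$ is irreducible, this determinant is $\pm1$ times a power of $\Res F=1$.

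Let $Y_1,\dots,Y_k$ be lifts of the points of $E$. By Vandermonde's formula,
$$\prod_{i<i'}|Y_i\wedge Y_{i'}|=|\det(b_l(Y_i))|\leq(k!)^\chi\prod_i\max_l|b_l(Y_i)|.$$
By \eqref{eq_uniform},
$$\log|b_l(Y)|\leq(t-1)\log\|F^j(Y)\|+(D-1)\log\|Y\|\leq(k-1)\phi_F(Y)+C(t+D)\omega.$$
Hence $\binom k2\Delta_f(E)\geq-Ck(t+D)\omega-\chi k\log k$. We conclude since $\log k\leq t+D\leq2^{1-j}k$.
\end{proof}

\subsection{Heights.}

Let $s\in\cP(\Qb)$, and let $L$ be a number field over which all the objects under discussion are defined. A place $v$ of $L$, normalized to extend a standard absolute value of $\Q$, gives an embedding of $L$ in $\C$ or in some $\C_p$. We mark the resulting local quantities with an index $v$. We write $\int(\cdot)\,dv$ for the sum over all places with weights $[L_v:\Q_v]/[L:\Q]$, so that $\int\chi_v\,dv=1$. The canonical height is
$$\hat h_f(x)=\int\phi_{F,v}(X)\,dv\geq0,$$
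and vanishes exactly on $\Prep(f)$. We also set
$$H(s)=\int\omega_v\,dv=1+\int\lambda_v\,dv\ \geq\ \max(1,h[f,g]).$$
The product formula and \eqref{eq_mahler} give
\begin{equation}\label{eq_global}
\int\Delta_{f,v}(E)\,dv=\frac2{\#E}\sum_{x\in E}\hat h_f(x),\qquad\int M_{F,v}(P)\,dv\geq0,
\end{equation}
the last integral being the sum of the canonical heights of the roots of $P$.

\subsection{Special and monomial pairs.}

These notions make sense over any algebraically closed field of characteristic zero, and are unchanged by extension of that field.

\begin{lemma}\label{lem_commute}
If $f^i\circ g$ commutes with $f^m$ for some $i\geq0$ and $m\geq1$, then $(f,g)$ is special.
\end{lemma}
\begin{proof}
The maps are defined over a finitely generated extension of $\Q$. Over its algebraic closure, Moriwaki's heights (\cite{Mo}) provide canonical heights $\hat h_f,\hat h_g$ vanishing exactly at the preperiodic points. Let $u=f^i\circ g$. The function $(\deg u)^{-1}\hat h_f\circ u$ differs from $\hat h_f$ by a bounded amount, and is multiplied by $d^m$ under $f^m$. It is therefore equal to $\hat h_f$. This gives $\hat h_f\circ g=e\,\hat h_f$, whence $\hat h_f=\hat h_g$.
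\end{proof}

\noindent Let $S\subset\cP$ be an irreducible closed subvariety over $\Qb$, with coordinate ring $R$. Its \emph{generic pair} is the tautological pair over an algebraic closure of $\mathrm{Frac}\,R$.

\begin{lemma}\label{lem_spread}
If the generic pair of $S$ is special, then so is every pair in $S(\C)$. If it is monomial, then so is every pair in a nonempty open subset of $S$ defined over $\Qb$.
\end{lemma}
\begin{proof}
Monomial pairs form a constructible set defined over $\Qb$, which gives the second claim. For the first, extend the evaluation $R\to\C$ at a given point to a place of the algebraic closure of $\mathrm{Frac}\,R$. Both maps commute with reduction at this place, since their resultants are $1$. A preperiodic point of the specialized $f$ is a root of the nonzero reduction of $F^a\wedge F^b$ for some $a>b$. It is thus the reduction of a preperiodic point of the generic $f$, hence of the generic $g$, and so it is preperiodic for the specialized $g$. The same holds with $f$ and $g$ exchanged.
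\end{proof}

\noindent At Archimedean places, we rely on the following known result.

\begin{theorem}[\cite{LP}, \cite{Zd}]\label{thm_lp}
If $K=\C$ and $\mu_f=\mu_g$, then $(f,g)$ is special or monomial.
\end{theorem}

\noindent When neither map is conjugate to a power map, to a Chebyshev polynomial up to sign, or to a Latt\`es map, this is \cite[Theorem A and Remark 2]{LP}; see also \cite{DM}. If one of them is, then so is the other by Zdunik's theorem, and the measure determines their common flat orbifold. In the Chebyshev and Latt\`es cases, the orbifold determines the preperiodic points. In the case of power maps it determines the two exceptional points, so that the pair is monomial.

\section{Non-Archimedean maps with the same canonical measure.}\label{sect_2}

In this Section, $K$ is non-Archimedean of residue characteristic zero.

\subsection{Reminders on the Berkovich line.}

The space $\Pan$ is a tree, and its non-classical points carry the path distance $\dist$. A \emph{direction} at a point $x$ is a connected component of $\Pan\setminus\{x\}$. Two open discs which meet are nested or cover $\Pan$. Let $w$ be a nonconstant rational map. We use the following facts.
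\begin{itemize}
\item[(B1)] The map $w$ induces a surjection $w_*$ from the directions at $x$ to those at $w(x)$, and $w(\vec v)\supset w_*\vec v$. For non-classical $x$, it sends a short segment leaving $x$ along $\vec v$ onto a segment leaving $w(x)$ along $w_*\vec v$, multiplying lengths by a positive integer, the multiplicity of $\vec v$. The multiplicities of the directions above a given one add up to the local degree $\deg_xw$ (\cite[Chapter 9]{BR}).
\item[(B2)] If an open disc $V$ contains no critical value of $w$, then $w^{-1}(V)$ is a disjoint union of $\deg w$ open discs, each mapped isomorphically onto $V$. This is because a disc has no nontrivial connected finite \'etale cover in residue characteristic zero (\cite[\S6.3]{Ber}).
\item[(B3)] The Julia set $J=\operatorname{supp}\mu_f$ satisfies $f^{-1}(J)=J$. Either $J$ is a single non-classical point, or $\mu_f$ has no atoms. If $x$ lies in $J$ or is non-classical, its iterated preimages equidistribute to $\mu_f$ (\cite{FRL}). So if $J$ is not a point, the backward orbit of such an $x$ has infinitely many points in each open set meeting $J$.
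\end{itemize}
Finally, an injective analytic self-map $\tau$ of the open unit disc multiplies distances between classical points by the constant $c=|\tau'(0)|\leq1$, and its image is an open disc of radius $c$. If $c<1$, the images of the iterates of $\tau$ shrink to a classical fixed point.

\subsection{The rigidity theorem.}

\begin{theorem}\label{thm_rigidity}
Assume that $\mu_f=\mu_g=:\mu$, and let $J$ be the support of $\mu$.
\begin{enumerate}
\item If $J$ is not contained in a segment, then $f^i\circ g$ commutes with $f^m$ for some $i\geq 0$ and $m\geq1$. In particular, $(f,g)$ is special.
\item If $J$ is contained in a segment, then $f^3\circ g=f\circ g\circ f^2$ on $J$.
\end{enumerate}
\end{theorem}

\begin{example}\label{exa_mcmullen}
Let $0<|t|<1$, $f(z)=z^3+tz^{-3}$ and $g(z)=2z^3+tz^{-3}$. The two maps act in the same way on the segment $[0,\infty]$, and have the same canonical measure, carried by a Cantor subset of that segment. Now $f$ has a fixed point reducing to $1$, and the orbit of this point under $g$ reduces to $1,2,16,\dots$. The pair is therefore not special.
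\end{example}

\noindent For the rest of this Section we assume $\mu_f=\mu_g=\mu$. By a \emph{word} we mean a nonempty composition $w$ of copies of $f$ and $g$. It satisfies $w^*\mu=(\deg w)\mu$ and $w^{-1}(J)=J$. Thus, if $w$ is injective and of constant local degree $k$ on a Borel set $A$, then
\begin{equation}\label{eq_jacobian}
\mu(A)=\frac k{\deg w}\,\mu(w(A)).
\end{equation}
We call a direction \emph{charged} if it meets $J$. By (B1),
\begin{equation}\label{eq_charged}
w_*\vec v\text{ is charged}\ \Longrightarrow\ \vec v\text{ is charged}.
\end{equation}

\subsection{Julia sets that branch.}

Assume that $J$ is not contained in a segment. In particular, $\mu$ has no atoms. As in Levin's work over $\C$ (\cite{Le}), we shall produce local symmetries of $\mu$ and show that there are only finitely many.

Some point of $\Pan$ has three charged directions. By \eqref{eq_charged} so do all its iterated preimages under $f$, and these form an infinite set by (B3). Hence $J$ is not contained in any finite tree.

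Fix $N$ with $2^{N}\geq8\max(d,e)$. The convex hull of the critical values of $f^N$ is a finite tree, and the components of its complement are open discs. Let $V$ be one which meets $J$. Then $\mu(V)>0$, and we choose a coordinate in which $V$ is the open unit disc. A \emph{branch} of a word $w$ is an open disc that $w$ maps isomorphically onto $V$. By \eqref{eq_jacobian}, it has mass $\mu(V)/\deg w$. The next count goes back to Lyubich and Freire--Lopes--Ma\~n\'e in the complex case.

\begin{lemma}\label{lem_branches}
Let $w=u_1\circ\dots\circ u_r$, where $r\geq N$, each $u_j$ is $f$ or $g$, and $u_1=\dots=u_N=f$. Then the union of the branches of $w$ has mass at least $\mu(V)/2$. Two branches of words of this form are either disjoint or nested.
\end{lemma}
\begin{proof}
Let $D_j\geq2^j$ be the degree of $u_1\circ\dots\circ u_j$, and $n_j$ the number of its branches. By (B2), $n_N=D_N$. These $n_j$ branches are disjoint, so at most $2\max(d,e)$ of them contain a critical value of $u_{j+1}$. Each of the others gives $\deg u_{j+1}$ branches at the next step. Therefore
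$$\frac{n_r}{D_r}\geq1-2\max(d,e)\sum_{j\geq N}2^{-j}\geq\frac12.$$
For the last claim, two branches have total mass less than $1$, so they cannot cover $\Pan$.
\end{proof}

\begin{lemma}\label{lem_classical}
Every open set meeting $J$ contains infinitely many classical points of $J$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_branches}, there are $n'>n\geq N$ such that a branch $U'$ of $f^{n'}$ meets a branch $U$ of $f^n$. Comparing masses, $U'\subsetneq U$. So $f^{n'-n}$ maps the disc $f^n(U')\subsetneq V$ isomorphically onto $V$. The inverse map $\sigma$ is an injective self-map of $V$ which is not onto, and the discs $\sigma^k(V)$ shrink to a classical point. They all have positive mass, so this point lies in $J$. We conclude by applying (B3) to it.
\end{proof}

\begin{lemma}\label{lem_symmetries}
Let $\Gamma$ be the set of injective analytic maps $\tau\colon V\to V$ such that $\mu(\tau(A))=\mu(A)$ for all Borel sets $A\subset V$. Then $\Gamma$ is finite.
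\end{lemma}
\begin{proof}
If some $\tau\in\Gamma$ were not onto, the discs $\tau^k(V)$ would shrink to an atom of $\mu$. So $\Gamma$ is a group of isometries of $V$.

Pick distinct classical points $z_0,z_1\in J\cap V$, and let $r=|z_0-z_1|$. The open discs of radius $r$ in $V$ are pairwise disjoint, and $\Gamma$ permutes them preserving their masses. The two discs centred at $z_0$ and $z_1$ have positive mass. Hence the subgroup $\Gamma_0$ stabilizing both has finite index, and it suffices to show that $\Gamma_0$ is trivial.

Let $\tau\in\Gamma_0$. It is an automorphism of the closed disc $\overline D$ of radius $r$ about $z_0$. Rescale so that $z_0=0$ and $z_1=1$. The reduction of $\tau$ is then an affine map fixing $0$ and $1$, so it is the identity. Thus $\tau(z)=z+\eta(z)$ on $\overline D$, where $\eta$ has supremum norm $\theta<1$ and is therefore $\theta$-Lipschitz. For classical $z\in\overline D$, induction on $n$ gives
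$$|\tau^n(z)-z-n\eta(z)|\leq\theta|\eta(z)|.$$
As $|n|=1$, we get $|\tau^n(z)-z|=|\eta(z)|$ for all $n\geq1$. If $\eta(z)\neq0$, the open disc of radius $|\eta(z)|$ about $z$ thus has pairwise disjoint images under the iterates of $\tau$. They all have the same mass, which must be zero, so $z\notin J$. Hence $\eta$ vanishes at all classical points of $J\cap\overline D$. These are infinite in number by Lemma \ref{lem_classical}, while a nonzero analytic function on a closed disc has finitely many zeros. So $\eta=0$, and $\tau$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigidity}(1).]
Take $n$ with $(n-N+1)\mu(V)/2>\#\Gamma$, and consider the words
$$w_i=f^i\circ g\circ f^{n-i},\qquad N\leq i\leq n.$$
They all have the same degree. By Lemma \ref{lem_branches}, some point lies in a branch $U_i$ of $w_i$ for more than $\#\Gamma$ indices $i$. These $U_i$ are nested; let $U_{i_0}$ be the smallest. For each of these indices,
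$$\tau_i=w_i\circ(w_{i_0}|_{U_{i_0}})^{-1}\colon V\to V$$
is injective, and belongs to $\Gamma$ by \eqref{eq_jacobian}. So $\tau_i=\tau_j$ for some $i<j$. Then $w_i=w_j$ on a disc, hence everywhere. Cancelling $f^{n-j}$ on the right shows that $f^i\circ g$ commutes with $f^{j-i}$, and Lemma \ref{lem_commute} applies.
\end{proof}

\subsection{Julia sets inside a segment.}

Maps of this kind are the affine Bernoulli maps of Favre--Rivera-Letelier (\cite{FRL2}); see also \cite{Luo}. We prove the structure that we need.

Assume that $J$ lies in a segment and is not a point. A segment has at most two classical points, so $J$ has none, by (B3). The smallest segment $I$ containing $J$ therefore has finite length $\ell>0$, and we identify it with $[0,\ell]$. Its endpoints lie in $J$.

\begin{lemma}\label{lem_bernoulli}
For each word $w$, there are points $0=p_1<q_1\leq p_2<\dots\leq p_r<q_r=\ell$ of $I$ such that:
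\begin{enumerate}
\item $w$ maps $[p_i,q_i]$ affinely onto $I$, with slope $\pm k_i$, where $k_i\geq2$ is the local degree of $w$ on $(p_i,q_i)$;
\item $J\subset\bigcup_i[p_i,q_i]$, and $p_{i+1}=\inf\big(J\cap(q_i,\ell]\big)$;
\item $w(p_{i+1})=w(q_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Points of $(0,\ell)$ have exactly two charged directions, and all other points of $\Pan$ have one. Let $w(x)\in(0,\ell)$. By (B1) and \eqref{eq_charged}, $x\in(0,\ell)$, and each charged direction at $w(x)$ has exactly one preimage at $x$, which is charged and has multiplicity $\deg_xw$. So near $x$ in $I$, the map $w$ is affine with values in $I$ and slope $\pm\deg_xw$.

It follows that $w^{-1}((0,\ell))$ is open in $(0,\ell)$, and that each of its components $(p_i,q_i)$ is mapped affinely onto $(0,\ell)$, with constant local degree $k_i$. Thus $\sum k_i=\deg w$ and $q_i-p_i=\ell/k_i$. If some $k_i$ were $1$, there would be a single component and $w$ would have degree $1$. This gives (1).

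As $\mu$ has no atoms, these intervals carry all the mass. By \eqref{eq_jacobian}, $J$ accumulates at $p_i$ from the right and at $q_i$ from the left. This gives (2), along with $p_1=0$ and $q_r=\ell$. Finally, $w([q_i,p_{i+1}])$ is connected and avoids $(0,\ell)$, so it cannot contain both endpoints of $I$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigidity}(2).]
If $J$ is a point, it is fixed by $f$ and $g$. Otherwise, we first show that two words $w,w'$ of the same degree $D$ with $w(0)=w'(0)$ agree on $J$. We mark the data of $w'$ with primes.

Suppose that $p_i=p_i'$ and $w(p_i)=w'(p_i)$, as is the case for $i=1$. Let $m(t)$ be the mass of the set of points of $I$ within distance $t$ of the endpoint $w(p_i)$. For small $t>0$, \eqref{eq_jacobian} gives
$$k_i\,m(k_it)=D\,\mu([p_i,p_i+t])=k_i'\,m(k_i't).$$
Since $m$ is positive and nondecreasing, $k_i=k_i'$. Hence $q_i=q_i'$, and $w=w'$ on $[p_i,q_i]$. If $q_i<\ell$, parts (2) and (3) of Lemma \ref{lem_bernoulli} give $p_{i+1}=p_{i+1}'$ and $w(p_{i+1})=w'(p_{i+1})$. The claim follows by induction.

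Now $f$ and $g$ map $\{0,\ell\}$ to itself. On this set, either $f$ is constant or $f^2$ is the identity. In both cases $f^3\circ g$ and $f\circ g\circ f^2$ agree on it, and they have the same degree.
\end{proof}

\subsection{An inequality between pairings.}

For any $s=(F,G)\in\cP$, over any of our fields, define the binary form
$$P_s=(F^3\circ G)\wedge(F\circ G\circ F^2).$$
If $P_s=0$, then $f\circ g$ commutes with $f^2$, so that $(f,g)$ is special by Lemma \ref{lem_commute}. When $P_s\neq0$, we set
$$T(s)=\phi_F(1,0)+\phi_F(0,1)+\phi_F(1,1),\qquad\Psi(s)=2(d+e)\big(T(s)-3d^4M_F(P_s)\big).$$
Since $\log\|P_s\|\leq C\omega$, estimates \eqref{eq_uniform} and \eqref{eq_gelfond} show that, at Archimedean and non-Archimedean places alike,
\begin{equation}\label{eq_psilower}
\Psi(s)\geq-C_1\omega.
\end{equation}

\begin{prop}\label{prop_inequality}
Let $K$ be non-Archimedean of residue characteristic zero. If $\mu_f=\mu_g$ and $(f,g)$ is not special, then $\lambda(s)\leq\Psi(s)$.
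\end{prop}
\begin{proof}
By Theorem \ref{thm_rigidity}, $J$ lies in a smallest segment $I$, of finite length $\ell\geq0$, and the words $w=f^3\circ g$ and $w'=f\circ g\circ f^2$ agree on $J$. By (P1), $\phi_F=\phi_G=:\phi$; we write $\gamma=\gamma_f$.

Let $\zeta$ be the Gauss point, $r=\dist(\zeta,I)$, and let $(x\cdot y)$ be the length of $[\zeta,x]\cap[\zeta,y]$. With $u=\phi-\log\|\cdot\|$, we have $\gamma(x,y)=(x\cdot y)+u(x)+u(y)$. So (P1) gives
\begin{equation}\label{eq_u}
u(x)=\frac\kappa2-\int(x\cdot y)\,d\mu(y),\qquad\text{where }\kappa=\iint(x\cdot y)\,d\mu(x)\,d\mu(y).
\end{equation}

\medskip\noindent\textit{First step: bounding $\lambda$ by $T$ and $\ell$.}
For $y\in I$ we have $0\leq(x\cdot y)\leq r+\ell$, and $(x\cdot y)\geq r$ if moreover $x\in I$. Hence $r\leq\kappa\leq r+\ell$ and $|u|\leq r+\ell$. From $\phi\circ F=d\phi$ we get
$$\log\|F(X)\|\leq d\log\|X\|+(d+1)(r+\ell),$$
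and likewise for $G$. So $\lambda\leq(d+e)(r+\ell)$.

The classical points $0,1,\infty$ lie in distinct directions at $\zeta$. For $y\in I$, at most one of $(0\cdot y)$, $(1\cdot y)$, $(\infty\cdot y)$ is therefore nonzero, and
$$T=u(0)+u(1)+u(\infty)\geq\frac{3\kappa}2-(r+\ell)\geq\frac r2-\ell.$$
It follows that
\begin{equation}\label{eq_step1}
\lambda\leq(d+e)(2T+3\ell).
\end{equation}

\medskip\noindent\textit{Second step: bounding $\ell$ by $M_F(P_s)$.}
Let $D=d^3e$. At classical points,
$$2D\phi-\log|P_s|=\gamma(w(x),w'(x)).$$
On $\Pan$, the left-hand side is continuous with values in $(-\infty,+\infty]$, and the right-hand side is lower semicontinuous. Classical points being dense, the inequality $\geq$ holds everywhere. We integrate it, using \eqref{eq_mahler}, the equality $w=w'$ on $J$, and $w_*\mu=\mu$:
$$-M_F(P_s)\geq\int\gamma(y,y)\,d\mu(y)=\int\dist(\zeta,y)\,d\mu(y)-\kappa=\frac12\iint\dist(x,y)\,d\mu(x)\,d\mu(y).$$
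Here the first equality comes from \eqref{eq_u}.

If $\ell>0$, apply Lemma \ref{lem_bernoulli} to $f^2$. Its slopes are products of two slopes of $f$, hence at least $4$ in absolute value. Its first and last intervals thus have length at most $\ell/4$, and mass at least $d^{-2}$ by \eqref{eq_jacobian}. So $-M_F(P_s)\geq d^{-4}\ell/2$, which also holds if $\ell=0$. Inserting this in \eqref{eq_step1} gives the result.
\end{proof}

\section{The limit of a sequence of pairs.}\label{sect_3}

\subsection{Rescaled limits and the extension property.}

Let $n$ run over an infinite set of positive integers, on which we fix a nonprincipal ultrafilter $\cU$. For each $n$, let $(K_n,|\cdot|_n)$ be $\C$ or some $\C_p$, with corresponding constant $\chi_n$, and let $t_n>0$. We assume that we are in one of two situations:
\begin{itemize}
\item[(A)] $K_n=\C$ and $t_n=1$ for all $n$;
\item[(NA)] $\chi_n/t_n\to0$, and $t_n^{-1}\log|p|_n\to0$ for every prime $p$.
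\end{itemize}
For $a=(a_n)\in\prod K_n$, set $|a|=\lim_\cU|a_n|_n^{1/t_n}$. The sequences with $|a|<\infty$ form a ring, and its quotient by those with $|a|=0$ is a valued field. Let $K$ be the completion of an algebraic closure of this field. We call the image of $(a_n)$ in $K$ its \emph{limit}.

In situation (A), $K=\C$. In situation (NA), the inequality $|a+b|_n\leq2^{\chi_n}\max(|a|_n,|b|_n)$ shows that $K$ is non-Archimedean. Its residue characteristic is zero, since $|p|=1$ for all primes $p$.

Let $s_n=(F_n,G_n)\in\cP(K_n)$ satisfy $\omega(s_n)=O(t_n)$. It has a limit $s=(F,G)\in\cP(K)$, with $\lambda(s)=\lim_\cU\lambda(s_n)/t_n$. We assume that $K$ is nontrivially valued, as is the case in (A) and whenever $\lambda(s)>0$. Any sequence of points $x_n\in\PP(K_n)$ also has a limit, obtained from lifts of norm $1$. The following is the analogue for sequences of the extension property of Deligne pairings in \cite[Theorem B]{Reb}.

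\begin{prop}\label{prop_extension}
Suppose that vectors $X_n$ have a limit $X\neq0$, that points $x_n,y_n$ have limits $x,y$, and that binary forms $P_n$ of fixed degree have a limit $P\neq0$. Then
$$\phi_F(X)=\lim_\cU\frac{\phi_{F_n}(X_n)}{t_n},\qquad\gamma_f(x,y)=\lim_\cU\frac{\gamma_{f_n}(x_n,y_n)}{t_n},\qquad M_F(P)=\lim_\cU\frac{M_{F_n}(P_n)}{t_n},$$
where both sides of the second equality are $+\infty$ if $x=y$. The same holds for $g$. In particular, $\Psi(s)=\lim_\cU\Psi(s_n)/t_n$ if $P_s\neq0$.
\end{prop}
\begin{proof}
For fixed $m$, the limit of $F_n^m(X_n)$ is $F^m(X)\neq0$, so that
$$\lim_\cU t_n^{-1}\log\|F_n^m(X_n)\|=\log\|F^m(X)\|.$$
By \eqref{eq_uniform} over $K_n$ and over $K$, the two sides of the first equality then differ by $O(d^{-m})$, for every $m$. This proves the first equality, and the second follows from the definition of $\gamma_f$. For the third, write $P_n=\prod_i(X\wedge Z_{n,i})$ with $\|Z_{n,i}\|=1$ for $i\geq2$. By \eqref{eq_gelfond}, $Z_{n,1}$ has a nonzero limit too. The limits of the $Z_{n,i}$ factor $P$, and we apply the first equality to each of them.
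\end{proof}

\subsection{Generic sequences with many small points.}

Let $S\subset\cP$ be an irreducible closed subvariety over $\Qb$, with coordinate ring $R$. A sequence $(s_n)$ in $S$ is \emph{generic} if each proper closed subset of $S$ defined over $\Qb$ contains $s_n$ for only finitely many $n$.

\begin{theorem}\label{thm_generic}
Let $s_n\in S(\Qb)$ be a generic sequence, indexed by an infinite set of integers $n\geq3$, and put $H_n=H(s_n)$. Assume that for each $n$ there is a set $E_n\subset\PP(\Qb)$ of $n$ points, containing $0$, $1$ and $\infty$, on which
$$\hat h_{f_n}+\hat h_{g_n}\leq H_n/n.$$
Then the generic pair of $S$ is special or monomial.
\end{theorem}

\begin{proof}
We assume that the generic pair is not special. The form $P_s$ is then nonzero over $R$, so $P_{s_n}\neq0$ for large $n$. Passing to a subsequence, $H_n$ is either bounded or tends to infinity. We shall select one place for each $n$, and pass to the limit.

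\medskip\noindent\textit{First step: the quantities to be controlled.}
The ring $R$ is countable; let $a_1,a_2,\dots$ be its nonzero elements. As $a_j$ is a polynomial in the coordinates, there is $c_j>0$, independent of $n$, such that whenever $a_j(s_n)\neq0$,
$$\int\big|\log|a_j(s_n)|_v\big|\,dv=2h(a_j(s_n))\leq c_jH_n.$$
Choose integers $j_n\to\infty$ slowly enough that, for large $n$, we have $(de)^{j_n}\leq n$ and $a_j(s_n)\neq0$ for all $j\leq j_n$. If $H_n\to\infty$, we also require $j_n(1+2\log j_n!)=o(H_n)$.

Fix a large $n$; local quantities now refer to $s_n$. For $1\leq j\leq j_n$, choose $E_{n,j}\subset E_n$ with $(de)^j$ elements, and set
$$\delta_{j,v}=\Delta_{f_n,v}(E_{n,j})+\Delta_{g_n,v}(E_{n,j})+2C_02^{-j}\omega_v.$$
This is nonnegative by Lemma \ref{lem_discrepancy}. By \eqref{eq_global} and $n\geq2^j$,
$$\int\delta_{j,v}\,dv\leq\big(2/n+2C_02^{-j}\big)H_n\leq C_22^{-j}H_n.$$
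Consequently, the sum of nonnegative terms
$$\Pi_v=\sum_{j=1}^{j_n}\left(\frac{\big|\log|a_j(s_n)|_v\big|}{2^jc_j}+\Big(\frac32\Big)^j\,\frac{\delta_{j,v}}{C_2}\right)$$
satisfies $\int\Pi_v\,dv\leq4H_n$.

\medskip\noindent\textit{Second step: choosing a place.}
Suppose first that $H_n$ is bounded. The Archimedean places have total weight $1$, so one of them, $v_n$, satisfies $\lambda_{v_n}+\Pi_{v_n}\leq5H_n$. We set $t_n=1$, and are in situation (A).

Suppose now that $H_n\to\infty$. Set $\Theta_v=j_n\big(\chi_v+\big|\log|j_n!|_v\big|\big)$, so that $\int\Theta_v\,dv=o(H_n)$. By \eqref{eq_global}, and since $0,1,\infty\in E_n$,
$$\int\Psi_v\,dv\leq2(d+e)\big(\hat h_{f_n}(0)+\hat h_{f_n}(1)+\hat h_{f_n}(\infty)\big)=o(H_n).$$
On the other hand, $\int\lambda_v\,dv=H_n-1$. For large $n$, there is therefore a place $v=v_n$ at which
\begin{equation}\label{eq_choice}
\Psi_v+\tfrac1{16}\Pi_v+\Theta_v<\tfrac12\lambda_v.
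\end{equation}
Once $j_n\geq2C_1$, the bound \eqref{eq_psilower} gives $\Psi_v\geq-C_1\lambda_v-\frac12\Theta_v$. Hence
$$\tfrac1{16}\Pi_v+\tfrac12\Theta_v<(C_1+1)\lambda_v.$$
We set $t_n=\lambda_{v_n}$, which is thus positive. The bound $\Theta_{v_n}=O(t_n)$ shows that $\chi_{v_n}$ and $\log|p|_{v_n}$, for any fixed prime $p$, are $O(t_n/j_n)$. So we are in situation (NA).

In both cases we extend $v_n$ to an embedding of $\Qb$ in $K_n=\C$ or $\C_p$, and we have
\begin{equation}\label{eq_bounds}
\omega_{v_n}=O(t_n),\qquad\Pi_{v_n}=O(t_n).
\end{equation}

\medskip\noindent\textit{Third step: the limit.}
Let $s\in\cP(K)$ be the limit of $(s_n)$, with maps $(f,g)$. In situation (NA) we have $\lambda(s)=1$, so $K$ is nontrivially valued. By \eqref{eq_bounds}, $\log|a_j(s_n)|_{v_n}=O(t_n)$ for each fixed $j$. Sending $a\in R$ to the limit of $a(s_n)$ is therefore an \emph{injective} ring homomorphism $R\to K$. In other words, $(f,g)$ is the generic pair of $S$, viewed over $K$. In particular, it is not special.

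By \eqref{eq_bounds} again, $\delta_{j,v_n}\leq c\,(2/3)^jt_n$ for $j\leq j_n$, with $c$ independent of $j$ and $n$. With Lemma \ref{lem_discrepancy}, and after increasing $c$, both discrepancies of $E_{n,j}$ at $v_n$ are at most $c\,(2/3)^jt_n$. Fix $j$, number the points of each $E_{n,j}$, and let $E^{(j)}\subset\PP(K)$ be the set of their limits. Each term in these discrepancies is bounded below by $-C\omega_{v_n}$. So Proposition \ref{prop_extension} shows that the $(de)^j$ limits are distinct, and that
$$\Delta_f(E^{(j)})\leq c\,(2/3)^j,\qquad\Delta_g(E^{(j)})\leq c\,(2/3)^j.$$
By (P2), the sets $E^{(j)}$ equidistribute both to $\mu_f$ and to $\mu_g$. Hence $\mu_f=\mu_g$.

In situation (NA), \eqref{eq_choice} and Proposition \ref{prop_extension} give $\Psi(s)\leq\frac12<1=\lambda(s)$, which contradicts Proposition \ref{prop_inequality}. We are thus in situation (A), and the generic pair is monomial by Theorem \ref{thm_lp}.
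\end{proof}

\section{Uniform bounds.}\label{sect_4}

We use the following observation twice. Given a sequence $(s_n)$ in $\cP(\C)$, let $S$ be minimal among the closed subsets of $\cP$ defined over $\Qb$ which contain $s_n$ for infinitely many $n$. Then $S$ is irreducible, and the terms lying in $S$ form a generic sequence in $S$. By Lemma \ref{lem_spread}, if no $s_n$ is special or monomial, then the generic pair of $S$ is neither special nor monomial.

\subsection{Points of small height.}

\begin{theorem}\label{thm_bogomolov}
There are $\varepsilon>0$ and $B$, depending only on $d$ and $e$, with the following property. If a pair $(f,g)$ over $\Qb$ is neither special nor monomial, then at most $B$ points $x\in\PP(\Qb)$ satisfy
$$\hat h_f(x)+\hat h_g(x)\leq\varepsilon\max(1,h[f,g]).$$
\end{theorem}
\begin{proof}
Otherwise, for each $n\geq3$ there is a pair $(f_n,g_n)$, neither special nor monomial, with $n$ points satisfying the inequality for $\varepsilon=1/n$. After a conjugation, three of these points are $0,1,\infty$. Let $s_n\in\cP(\Qb)$ lift the pair, and recall that $\max(1,h[f_n,g_n])\leq H(s_n)$. The subvariety $S$ given by the observation above then contradicts Theorem \ref{thm_generic}.
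\end{proof}

\subsection{Common preperiodic points over the complex numbers.}

\begin{theorem}\label{thm_complex}
There is $B$, depending only on $d$ and $e$, such that every pair $(f,g)$ over $\C$ which is not special has at most $B$ common preperiodic points.
\end{theorem}
\begin{proof}
The preperiodic points of $az^{\pm d}$ in $\C^*$ form a coset of the group of roots of unity. A monomial pair which is not special therefore has exactly two common preperiodic points.

If the statement fails, then for each $n\geq3$ there is $s_n\in\cP(\C)$, neither special nor monomial, with $n$ common preperiodic points. We may assume that $0,1,\infty$ are among them. Let $S$ be given by the observation above, and keep only the terms lying in $S$. Enumerate the proper closed subsets of $S$ defined over $\Qb$ as $S_1,S_2,\dots$.

Fix $n$, and consider the following conditions on a point $s\in S$ and on $n$ points of $\PP$:
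\begin{itemize}
\item the points are distinct, and include $0,1,\infty$;
\item they satisfy the same preperiodicity equations, one for each point and each map, as the $n$ given points of $s_n$;
\item $s\notin S_j$ for every $j\leq n$ such that $s_n\notin S_j$.
\end{itemize}
These define a constructible set over $\Qb$ which has a complex point. So it has a $\Qb$-point, lying above some $s_n'\in S(\Qb)$. The sequence $(s'_n)$ is generic in $S$, and its $n$ marked points have canonical height zero for both maps. This contradicts Theorem \ref{thm_generic}.
\end{proof}

\subsection{The Arakelov--Zhang pairing, and further remarks.}

For a pair over $\Qb$, the Arakelov--Zhang pairing $\langle f,g\rangle$ is the arithmetic degree of the Deligne pairing of the two adelic canonical metrics. By Petsche--Szpiro--Tucker (\cite[Theorem 1]{PST}), it is the limit of $\hat h_g(x_n)$ along any sequence of distinct points with $\hat h_f(x_n)\to0$.

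\begin{corollary}\label{cor_az}
If $(f,g)$ is neither special nor monomial, then
$$\varepsilon\max(1,h[f,g])\leq\langle f,g\rangle\leq C\max(1,h[f,g]).$$
\end{corollary}
\begin{proof}
Take the $x_n$ in $\Prep(f)$. The lower bound follows from Theorem \ref{thm_bogomolov}. For the upper bound, \eqref{eq_uniform} gives $|\hat h_f-\hat h_g|\leq CH(s)$. Moreover, $\Res F=\Res G=1$ implies that $\log\|F\|_v$ and $\log\|G\|_v$ are at least $-C\chi_v$, so that $H(s)\leq h(f)+h(g)+C$. It remains to take the infimum over conjugates.
\end{proof}

\begin{remark}
The constants $B$ and $\varepsilon$ come from a compactness argument, and our proof gives no effective value for them.
\end{remark}

\begin{remark}
Theorems A and B concern the small points on the diagonal of $\PP\times\PP$ for the product map $(f,g)$. One expects similar bounds for all curves of bounded degree, as obtained in \cite{MS} along one-parameter families. Our method would require a version of Theorem \ref{thm_rigidity} for algebraic correspondences, which we do not prove here.
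\end{remark}

\end{document}
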